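\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ms}{\mathbf{M}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\Cyc}{\mathcal{Z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\res}{\mathbin{\llcorner}}
\numberwithin{equation}{section}

\begin{document}

\title{Filling and sweeping out cycles under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove isoperimetric inequalities for mod $2$ cycles whose constants depend only on the dimension, a lower sectional curvature bound and the diameter. The manifold may be arbitrarily collapsed. Every homology class has a representative of bounded volume, and all homological filling functions are bounded by one affine function. The corresponding inequality also holds for families of cycles. With integer coefficients the volume bound fails, even in nonnegative curvature.
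\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the size of cycles, and of the chains they bound, in manifolds with sectional curvature bounded below. Gromov \cite{Gro81} proved that the Betti numbers of a closed manifold are bounded in terms of its dimension, its diameter and a lower curvature bound. Abresch \cite{Abr} improved the constant, and Weiss \cite{Wei} obtained a version on the level of homotopy types. These theorems count homology classes. They do not bound the volume of a cycle in a given class, or the volume needed to fill a cycle that bounds. Such volumes matter in the work of Nabutovsky and Rotman \cite{NR06}, who estimated the smallest volume of a minimal variety by homological filling functions. Their work leaves the problem of controlling these functions by curvature and diameter. We solve this problem for mod $2$ coefficients and a lower sectional curvature bound. We first fix the terminology.

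\begin{definition}
For a subset $X$ of a closed Riemannian manifold $M$, let $\I_j(X)$ be the group of rectifiable $j$-chains mod $2$ with compact support in $X$, finite mass $\Ms$ and finite boundary mass \cite{Fle}, \cite[4.2.26]{Fed}. The space $\Cyc_k(M)$ of $k$-cycles carries the topology of the flat norm $\Fl$. Homology has coefficients in $\Z_2$ unless stated otherwise.
\end{definition}

\begin{definition}
The \emph{filling volume} of a null-homologous cycle $z$ is the infimum of $\Ms(c)$ over all $c$ with $\partial c=z$. The \emph{homological filling function} $FH_k(v)$ is the supremum of the filling volumes of null-homologous $k$-cycles of mass at most $v$.
\end{definition}

The estimates for filling functions in general codimension that we know of assume that $M$ is not collapsed. A lower volume bound gives uniform local contractibility, by Grove and Petersen \cite{GP}. Wu and Zhu \cite{WZ} bounded the first filling function of noncollapsed four-manifolds with bounded Ricci curvature; see Zhang and Zhu \cite{ZZ} for recent relative and mod $2$ filling bounds. In a collapsed manifold small balls carry topology, and a very short loop may bound only large surfaces. Our first theorem needs no assumption on the volume.

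\begin{maintheorem}\label{thm:A}
Let $M^n$ be a closed connected Riemannian manifold with $Sec_M\ge-\kappa^2$ and diameter at most $D$. There is a constant $C=C(n,\kappa D)$ with the following property. For every $j$ and every $c\in\I_j(M)$ there is $c'\in\I_j(M)$ such that $c+c'$ is a boundary and
\[
\Ms(c')\le C\big(D\,\Ms(\partial c)+D^j\big).
\]
In particular, for every $k$:
\begin{itemize}
\item[(i)] each class in $H_k(M;\Z_2)$ contains a cycle of mass at most $CD^k$;
\item[(ii)] $FH_k(v)\le C(Dv+D^{k+1})$ for all $v\geq 0$.
\end{itemize}
\end{maintheorem}

If $Sec_M\ge0$, the constant depends only on $n$. Section \ref{sec:examples} shows that the term $D^{k+1}$ in (ii) cannot be removed, and that (i) is false over $\Z$.

We next consider families of cycles. Almgren \cite{Alm} constructed isomorphisms $\pi_m(\Cyc_k(M),0)\cong H_{k+m}(M)$; for mod $2$ coefficients see also \cite{Pit,Gut}. A chain of small mass need not be swept out by cycles of small mass, so Theorem \ref{thm:A} does not by itself control families.

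\begin{definition}
For $a\in H_{k+m}(M)$, the \emph{width} $W_k(a)$ is the infimum of $\sup_t\Ms(\Phi(t))$ over all continuous maps $\Phi:(\mathbb D^m,\partial\mathbb D^m)\to(\Cyc_k(M),0)$ that represent $a$.
\end{definition}

For loops, Gromov \cite{Gro78} and Nabutovsky and Rotman \cite{NR13} showed how to shorten families in a simply connected manifold, with constants that depend on how efficiently single loops contract. Frankel and Katz \cite{FK} showed that the diameter alone does not control such contractions. For hypersurfaces, Glynn-Adey and Liokumovich \cite{GL} and Sabourau \cite{Sab} bounded the width of the fundamental class under a lower Ricci bound. Our second theorem applies in every dimension, to every homotopy class, and with prescribed boundary values.

\begin{maintheorem}\label{thm:B}
Let $M$ be as in Theorem \ref{thm:A}, and let $1\le k\le n-1$ and $m\ge1$. Suppose that $\Phi:\mathbb D^m\to\Cyc_k(M)$ is continuous and that $\Ms(\Phi(t))\le A$ for $t\in\partial\mathbb D^m$. Then $\Phi$ is homotopic, relative to $\partial\mathbb D^m$, to a map $\Phi'$ with
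\[
\sup_{t\in\mathbb D^m}\Ms(\Phi'(t))\le C(n,m,\kappa D)\,(A+D^k).
\]
\end{maintheorem}

\begin{maincorollary}\label{cor:C}
Let $M$ and $k$ be as in Theorem \ref{thm:B}. There is $C=C(n,\kappa D)$ such that:
\begin{itemize}
\item[(i)] $W_k(a)\le CD^k$ for every homology class $a$ of degree greater than $k$;
\item[(ii)] any two homologous $k$-cycles of mass at most $A$ are joined by a path of cycles of mass at most $C(A+D^k)$.
\end{itemize}
\end{maincorollary}

The outline of the proof is Gromov's \cite{Gro81}. A ball is either deformed into a much smaller one or covered by smaller balls, and an angle count limits the number of covering steps. To keep track of volumes the deformation must be uniformly Lipschitz. We use the gradient flow of the distance from a sphere, as Mitsuishi and Yamaguchi \cite{MY} did to prove Lipschitz contractibility of Alexandrov spaces. Gromov's rank of a pair of balls is replaced by the relative property in Theorem \ref{thm:A}, which passes through the \v Cech complex of a cover. Families are treated by placing them in the higher degrees of a single normed chain complex. For other uses of normed chain complexes in filling problems, see \cite{HL}. The constants we obtain are very large, and the argument does not apply under a lower Ricci bound.

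Section \ref{sec:complex} sets up the chain complex and defines the property to be proved. Section \ref{sec:estimates} shows that this property survives deformation and gluing. The induction, and with it Theorem \ref{thm:A}, is in Section \ref{sec:filling}. Theorem \ref{thm:B} and Corollary \ref{cor:C} are proved in Section \ref{sec:families}, and Section \ref{sec:examples} contains the counterexamples. The comparison geometry is in Appendix \ref{sec:comparison}.

\section{A chain complex of families of cycles}\label{sec:complex}

Multiply all distances by $\max\{\kappa,1/D\}$. We may then assume that $Sec_M\ge-1$ and $1\le D$, and we allow the final constants to depend on $D$. Fix $k,m\geq1$ and a parameter $\Lambda\ge1$. Constants $C$ depend only on $n$, $m$ and the quantities indicated. Constants $C_M$ may also depend on $M$. \emph{No constant depends on $\Lambda$.}

We use two standard properties of chains \cite{Fed,Fle}. If $f$ is $1$-Lipschitz and $c\in\I_j(M)$, then for almost every $a$,
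\begin{equation}\label{eq:slice}
\partial(c\res\{f<a\})=(\partial c)\res\{f<a\}+\langle c,f,a\rangle,
\qquad \int\Ms\langle c,f,a\rangle\,da\le\Ms(c).
\end{equation}
If $\Psi_t$ is a locally Lipschitz homotopy through locally $2$-Lipschitz maps, whose tracks have speed at most $v$, then the prism operator $P$ of a time interval $[t,t']$ satisfies
\begin{equation}\label{eq:prism}
\partial Pc+P\partial c=\Psi_{t\#}c+\Psi_{t'\#}c,\qquad \Ms(Pc)\le2^nv(t'-t)\Ms(c).
\end{equation}

Simplicial complexes have ordered vertices, and $\lambda:\sd^NT\to T$ denotes the iterated last vertex map of the barycentric subdivision. We use two standard facts about simplicial sets \cite[Chapter III]{GJ}.

\begin{itemize}
\item[(S1)] (Dold--Kan.) Let $V$ be a simplicial $\Z_2$-vector space, and let $N_dV=\bigcap_{i\ge1}\ker d_i$ with $\partial=d_0$. Simplicial maps $T\to V$ correspond to chain maps $\psi:C_*(T)\to N_*V$. The value of the simplicial map on a $d$-simplex $\tau$ is a sum of at most $C(d)$ degeneracies of values of $\psi$ on faces of $\tau$. A chain homotopy vanishing on a subcomplex gives a homotopy relative to it. The normalization $(V_*,\sum d_i)\to N_*V$ is a chain map, given in degree $d$ by a sum of at most $C(d)$ simplicial operators.
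\item[(S2)] (Simplicial approximation.) Let $T_0\subset T$ be finite complexes, and let $f$ be a continuous map from $T$ to the realization of a simplicial set, simplicial on $T_0$. For large $N$, the map $f\circ\lambda$ is homotopic relative to $\sd^NT_0$ to a simplicial map on $\sd^NT$. This follows from Kan's theorem on $\mathrm{Ex}^\infty$.
\end{itemize}

\begin{definition}
A \emph{discrete family} in $X$ over a complex $T$ is a linear map $\varphi:C_*(T;\Z_2)\to\I_{k+*}(X)$ with $\partial\varphi=\varphi\partial$. In particular, vertices go to $k$-cycles. Its \emph{weight} is
\[
\w(\varphi)=\sup_\tau\ \Lambda^{\dim\tau}\,\Ms(\varphi(\tau)).
\]
\end{definition}

When $\Lambda$ is large, a family of bounded weight consists of cycles of bounded mass, and neighbouring cycles are close in the flat norm.

The families over the standard simplices form a simplicial vector space $\Gamma(X)$. Simplicial maps $T\to\Gamma(X)$ are the same as families over $T$. Evaluation on the top simplex identifies $N_d\Gamma(X)$ with $\I_{k+d}(X)$ for $d\ge1$. The realization $G(X)$ of $\Gamma(X)$ is an abelian group in compactly generated spaces, and $\pi_d(G(M))=H_{k+d}(M)$. The families of weight at most $A$ form a subcomplex $G^A(X)$, and $G^A+G^{A'}\subset G^{A+A'}$.

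Let $F_d(X)$ be the space of continuous maps $x:\Delta^d\to G(X)$ that take vertices to vertices. Let $\w(x)$ be the least $A$ such that the image of $x$ lies in $G^A(X)$. Then $F(X)$ is a simplicial vector space containing $\Gamma(X)$, and $F_0(X)$ is the group of $k$-cycles in $X$. We can therefore splice two complexes together:
\[
\mathcal W_j(X)=\begin{cases}\I_j(X),& j\le k,\\ N_{j-k}F(X),& j>k.\end{cases}
\]
The inclusion of $\Gamma$ in $F$ gives a chain map $\iota:\I_*(X)\to\mathcal W_*(X)$, which is the identity in degrees $j\le k$ and commutes with inclusions of subsets.

At a scale $r>0$ we use the norms
\begin{equation}\label{eq:norms}
\|x\|=\begin{cases}
r^{-j}\Ms(x),& x\in\I_j,\ j\le k,\\
r^{-k}\Lambda^{j-k}\Ms(x),& x\in\I_j,\ j>k,\\
r^{-k}\w(x),& x\in\mathcal W_j,\ j>k.
\end{cases}
\end{equation}
They are subadditive, and $\|\iota x\|\le\|x\|+\|\partial x\|$.

\begin{definition}\label{def:efficient}
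Let $X\subset Y\subset M$ and $E\ge1$. The pair $(X,Y)$ is \emph{$E$-efficient at scale $r$} if the following hold.
\begin{itemize}
\item[(a)] For every $j$ and $c\in\I_j(X)$ there is $b\in\I_{j+1}(Y)$ with
\[
\Ms(c+\partial b)\le E\big(r\,\Ms(\partial c)+r^j\big).
\]
\item[(b)] For $1\le d\le m$ and $A\ge0$, every map $(\mathbb D^d,\partial\mathbb D^d)\to(G(X),G^A(X))$ is homotopic in $G(Y)$, relative to the boundary, to a map into $G^{E(A+r^k)}(Y)$.
\end{itemize}
\end{definition}

Efficiency is preserved if $X$ shrinks or if $Y$ or $r$ grows. Dividing $r$ by a bounded factor multiplies $E$ by a bounded factor. By the compression criterion for relative homotopy groups, it is enough to check (b) after changing the map by a homotopy of pairs with boundary values in $G^{E(A+r^k)}(Y)$.

\begin{lemma}\label{lem:algebraic}
Let $(X,Y)$ be $E$-efficient at scale $r$. For $j\le k+m$ and $x\in\mathcal W_j(X)$ there is $b\in\mathcal W_{j+1}(Y)$ with $\|x+\partial b\|\le E(\|\partial x\|+1)$.
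\end{lemma}

\begin{proof}
For $j\le k$ use (a), and apply $\iota$ to $b$. For $j=k+d$, the map $x$ vanishes on all faces of $\Delta^d$ but one, where it equals $\partial x$. Let $x'$ be the map given by (b). Then $x+x'$ vanishes on $\partial\Delta^d$ and is null-homotopic relative to it. Hence $x+x'=\partial b$ for some $b\in N_{d+1}F(Y)$.
\end{proof}

It is convenient to allow $k=\infty$ in \eqref{eq:norms} and Lemma \ref{lem:algebraic}. Then $\mathcal W=\I$, and the lemma is just (a).

\section{Deformation and gluing estimates}\label{sec:estimates}

\subsection{Estimates under Lipschitz deformation}

Let $X$ be open. We say that $X$ \emph{deforms in $Y$ into $X'$ at scale $r$} if there is a locally Lipschitz map $\Psi:[0,1]\times X\to Y$ such that $\Psi_0$ is the inclusion, $\Psi_1(X)\subset X'$, each $\Psi_t$ is locally $2$-Lipschitz, and the tracks have speed at most $100r$.

\begin{lemma}\label{lem:deform}
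Suppose that $X$ deforms in $Y$ into $X'$ at scale $r$, and that $(X',Y)$ is $E$-efficient at a scale $r'\le2r$. Then $(X,Y)$ is $CE$-efficient at scale $r$.
\end{lemma}

\begin{proof}
Let $c\in\I_j(X)$, and let $b$ be given by (a) for $\Psi_{1\#}c$. By \eqref{eq:prism},
\[
c+\partial(Pc+b)=P\partial c+(\Psi_{1\#}c+\partial b).
\]
The right side has mass at most $CE(r\Ms(\partial c)+r^j)$. This proves (a).

For (b), divide $[0,1]$ into intervals $[t_0,t_1]$ of length at most $1/(100r\Lambda)$. On each interval we define a simplicial homotopy $\Gamma(X)\times\Delta^1\to\Gamma(Y)$. Given a family $\varphi$ over $\Delta^d$ and a nondecreasing map $\theta:\{0,\dots,d\}\to\{0,1\}$, assign to the face $\tau=(v_0,\dots,v_e)$ the chain
\[
(\Psi_{t_{\theta(v_e)}})_\#\,\varphi(\tau)+\big(\theta(v_e)-\theta(v_{e-1})\big)\,P\varphi(v_0,\dots,v_{e-1}),
\]
omitting the second term if $e=0$. This is the Alexander--Whitney formula, so it defines a discrete family. By \eqref{eq:prism} its weight is at most $2^{n+1}\w(\varphi)$.

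Concatenating these homotopies shows that the inclusion and $\Psi_{1\#}$ are homotopic as maps of pairs
\[
(G(X),G^A(X))\to(G(Y),G^{2^{n+1}A}(Y)).
\]
The second map factors through $(G(X'),G^{2^{n+1}A}(X'))$, so (b) follows.
\end{proof}

\begin{lemma}\label{lem:tiny}
There is $r_M>0$ such that $(B(x,r),B(x,r))$ is $C$-efficient at scale $r$ for all $x\in M$ and $r\le r_M$.
\end{lemma}

\begin{proof}
For small $r_M$, radial contraction deforms the ball into $\{x\}$ at scale $r$. The pair $(\{x\},\{x\})$ is $1$-efficient at every scale. Indeed, $G(\{x\})$ is a point, $\I_j(\{x\})=0$ for $j>0$, and every $0$-chain supported at $x$ has mass at most $1$. Now apply Lemma \ref{lem:deform}.
\end{proof}

The mass bound for $0$-chains in this proof is the step that fails over $\Z$.

\subsection{Estimates under gluing}

Let $X$ be compact and covered by balls $B(y_l,\rho)$, $1\le l\le N$. For $\sigma\subset\{1,\dots,N\}$ put
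\[
X_\sigma=X\cap\bigcap_{l\in\sigma}\overline B(y_l,2\rho),\qquad X_\emptyset=X.
\]
A \emph{\v Cech chain} of \v Cech degree $a\ge-1$ and dimension $i$ is a collection $x=(x_\sigma)$ with $|\sigma|=a+1$ and $x_\sigma\in\I_i(X_\sigma)$. Masses and norms of collections are sums over $\sigma$. Let $\partial$ act componentwise, and put $(\delta x)_\sigma=\sum_{l\notin\sigma}x_{\sigma\cup\{l\}}$. Then $\delta^2=0$, $\delta\partial=\partial\delta$ and $\Ms(\delta x)\le(a+1)\Ms(x)$.

\begin{lemma}\label{lem:cut}
If $\delta x=0$, then $x=\delta x'$ for a \v Cech chain $x'$ with
\[
\Ms(x')\le\Ms(x),\qquad \Ms(\partial x')\le\Ms(\partial x)+2N\rho^{-1}\Ms(x).
\]
For \v Cech degree $-1$ no hypothesis is needed.
\end{lemma}

\begin{proof}
Let $f_l=\min_{l'\le l}d(y_{l'},\cdot)$. By \eqref{eq:slice} there is $u\in(\rho,2\rho)$ such that the slices $\langle x_\sigma,f_l,u\rangle$ exist and have total mass at most $N\rho^{-1}\Ms(x)$. The sets $Q_1=\{f_1<u\}$ and $Q_l=\{f_l<u\}\setminus\{f_{l-1}<u\}$ partition $X$, and $Q_l\subset B(y_l,2\rho)$. Put
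\[
(sx)_\sigma=\sum_{l\in\sigma}x_{\sigma\setminus\{l\}}\res Q_l.
\]
In $\delta sx+s\delta x$ the mixed terms cancel in pairs. What remains in the component $\sigma$ is $\sum_lx_\sigma\res Q_l=x_\sigma$. So we can take $x'=sx$, and the estimates follow from \eqref{eq:slice}.
\end{proof}

Let $\check C_*$ be the total complex of the \v Cech chains with $a\ge0$. It is graded by $a+i$ and has differential $\mathsf d=\partial+\delta$, where $\delta$ is omitted in \v Cech degree $0$. The omitted map is a chain map $\epsilon:\check C_*\to\I_*(X)$. We write $x_a$ for the part of $x$ of \v Cech degree $a$.

\begin{lemma}\label{lem:lift}
Let $\tilde z\in\check C_{j-1}$ and $c\in\I_j(X)$ satisfy $\mathsf d\tilde z=0$ and $\partial c=\epsilon\tilde z$. Then there is $\tilde c\in\check C_j$ with $\mathsf d\tilde c=\tilde z$ and $\epsilon\tilde c=c$. Setting $p_0=c$ and $p_{a+1}=\tilde z_a+\partial\tilde c_a$, we have
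\begin{equation}\label{eq:lift}
\Ms(\tilde c_a)\le\Ms(p_a),\qquad
\Ms(\partial\tilde c_a)\le(a+1)\Ms(\tilde z_a)+2N\rho^{-1}\Ms(p_a).
\end{equation}
If $\Lambda\rho\ge1$ and $j\le n+m$, then in the norms \eqref{eq:norms} at scale $\rho$,
\[
\|\tilde c\|+\|\partial\tilde c\|\le C(N)\big(\|c\|+\|\tilde z\|\big).
\]
\end{lemma}

\begin{proof}
We choose $\tilde c_a$ with $\delta\tilde c_a=p_a$ successively, by Lemma \ref{lem:cut}. The hypotheses give $\partial p_0=\delta\tilde z_0$, and $\partial p_a=\partial\tilde z_{a-1}=\delta\tilde z_a$ for $a\ge1$. Therefore $\delta p_{a+1}=\delta\tilde z_a+\partial p_a=0$, and the construction continues. It ends at $a=j$, since $p_{j+1}$ has negative dimension. This gives the two identities and \eqref{eq:lift}.

If $\Lambda\rho\ge1$, the factor multiplying the mass in \eqref{eq:norms} in dimension $i-1$ is at most $\rho$ times the factor in dimension $i$. Hence $\|\partial\tilde c_a\|\le(a+1)\|\tilde z_a\|+2N\|p_a\|$. The last estimate follows by induction on $a$.
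\end{proof}

Applying Lemma \ref{lem:lift} to one simplex at a time, in order of dimension, lifts any discrete family $\varphi$ in $X$ to a chain map
\begin{equation}\label{eq:familylift}
\tilde\varphi:C_*(T)\to\check C_{k+*},\qquad\epsilon\tilde\varphi=\varphi.
\end{equation}
The bounds for $\tilde\varphi(\tau)$ involve only the values of $\varphi$ on the faces of $\tau$. Each simplex uses its own cuts, so the size of $T$ plays no role.

Put $t_*=(m+1)(n+m+1)$ and $\Theta=3\cdot64^{t_*}$.

\begin{proposition}\label{prop:glue}
Let $X$ be as above, with $\Lambda\rho\ge1$. Suppose that the pair $(B(y_l,r),B(y_l,32r))$ is $E$-efficient at scale $r$ for all $l$ and all $r\le\Theta\rho$. Put $Y=\bigcup_lB(y_l,\Theta\rho)$. Then $(X,Y)$ is $C(N,E)$-efficient at scale $\rho$.
\end{proposition}

\begin{proof}
All norms are taken at scale $\rho$. Let $\rho_t=3\cdot64^t\rho$ for $0\le t\le t_*$. For nonempty $\sigma$ with $X_\sigma\ne\emptyset$ put
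\[
U^t_\sigma=\bigcap_{l\in\sigma}B(y_l,\rho_t)\supset X_\sigma.
\]
The centers $y_l$, $l\in\sigma$, are within $4\rho$ of each other. So for $l\in\sigma$,
\[
U^t_\sigma\subset B(y_l,\rho_t)\subset B(y_l,32\rho_t)\subset U_\sigma^{t+1}.
\]
Thus $(U^t_\sigma,U^{t+1}_\sigma)$ is $CE$-efficient at scale $\rho$. Let $\Tot^t$ be the total complex with components $\mathcal W_*(U^t_\sigma)$, over the same sets $\sigma$, with $\mathsf d$ and $\epsilon$ as before. We have chain maps $\iota:\check C\to\Tot^0$ and $\epsilon:\Tot^t\to\mathcal W(Y)$.

\medskip\noindent\textbf{Step 1: improving one element.}
Let $x\in\Tot^t_j$, where $j\le k+m$ and $t+j+1\le t_*$. We claim that there is $b\in\Tot^{t+j+1}_{j+1}$ with
\begin{equation}\label{eq:improve}
\|x+\mathsf db\|\le C(N,E)\big(\|\mathsf dx\|+1\big).
\end{equation}
We correct the components in decreasing order of \v Cech degree, from $j$ to $0$. Suppose that those of \v Cech degree greater than $a$ already satisfy such a bound. For $|\sigma|=a+1$,
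\[
\partial x_\sigma=(\mathsf dx)_\sigma+\sum_{l\notin\sigma}x_{\sigma\cup\{l\}}
\]
then satisfies one too. Lemma \ref{lem:algebraic} gives $b_\sigma$, in the next larger set $U_\sigma$, such that $x_\sigma+\partial b_\sigma$ is bounded in the same way. Add $\mathsf db_\sigma$ to $x$ for all these $\sigma$. This leaves $\mathsf dx$ unchanged, and otherwise affects only \v Cech degree $a-1$. Each value of $a$ raises $t$ by one, so the claim follows.

\medskip\noindent\textbf{Step 2: proof of (a).}
Here we take $k=\infty$. Given $c\in\I_j(X)$, apply Lemma \ref{lem:lift} to $\partial c$. This gives a cycle $\tilde z$ with $\epsilon\tilde z=\partial c$ and $\|\tilde z\|\le C(N)\|\partial c\|$. Apply it again to get $\tilde c$ with $\mathsf d\tilde c=\tilde z$ and $\epsilon\tilde c=c$. Step 1 gives $b$ with
\[
\|c+\partial\epsilon b\|\le\|\tilde c+\mathsf db\|\le C(N,E)(\|\partial c\|+1).
\]

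\medskip\noindent\textbf{Step 3: proof of (b).}
Apply (S2) first on the boundary and then on the disc. We may then assume that the given map is a discrete family $\varphi$ over a triangulated $d$-disc $T$, with weight at most $A$ on $\partial T$. Let $\psi=\iota\tilde\varphi$, with $\tilde\varphi$ as in \eqref{eq:familylift}. Then $\|\psi(\tau)\|\le C(N)A\rho^{-k}$ for $\tau\subset\partial T$.

We treat the remaining simplices in increasing order of dimension. Suppose that
\begin{equation}\label{eq:simplexbound}
\|\psi(\tau)\|\le C(N,E)(A\rho^{-k}+1)
\end{equation}
for all simplices of dimension less than $e$. For an $e$-simplex $\tau\not\subset\partial T$, the element $\mathsf d\psi(\tau)=\psi(\partial\tau)$ satisfies a bound of the same form. Let $b(\tau)$ be given by \eqref{eq:improve} for $x=\psi(\tau)$, and let $b$ vanish on all other simplices. Replace $\psi$ by $\psi+\mathsf db+b\partial$. Now \eqref{eq:simplexbound} holds in dimension $e$ as well, with a larger constant.

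After at most $m+1$ rounds the index $t$ is at most $t_*$. The chain map $\epsilon\psi$ takes values in $N_*F(Y)$. It satisfies \eqref{eq:simplexbound} on every simplex, and it is chain homotopic to $\iota\varphi$ by a homotopy vanishing on $\partial T$. By (S1) it defines a continuous map $T\to G(Y)$ of weight at most $C(N,E)(A+\rho^k)$, homotopic to $\varphi$ relative to $\partial T$.
\end{proof}

\section{Filling estimates}\label{sec:filling}

For $q\in M$ and $s>0$, let $\Sigma(q,s)$ be the set of unit vectors at $q$ whose geodesics minimize up to length $s$. Let $\nu(q,s)$ be the largest number of vectors in $\Sigma(q,s)$ with pairwise angles greater than $\pi/4$. This number is nonincreasing in $s$, and it is at most some $\nu_0=\nu_0(n)$. The only geometric input, besides the Bishop--Gromov inequality, is the following lemma. It is proved in Appendix \ref{sec:comparison}.

\begin{lemma}\label{lem:contract}
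Let $R=1100r\le1$ and $0<s\le r$. If $\nu(q,s)=\nu(q,R)$, then $B(q,11r)$ deforms in $B(q,22r)$ into $B(q,2s)$ at scale $r$.
\end{lemma}

The ratio $r/s$ may be arbitrarily large here. Put $r_0=1/1100$ and $\theta=1/(2200\,\Theta)$. From now on assume that
\begin{equation}\label{eq:Lambda}
\Lambda\ge\max\{2/(\theta r_M),\ \Theta/r_0\}.
\end{equation}

\begin{theorem}\label{thm:local}
There is $E=E(n,m)$ such that $(B(x,r),B(x,32r))$ is $E$-efficient at scale $r$ for all $x\in M$ and $r\le r_0$.
\end{theorem}

\begin{proof}
Say that $(x,r)$, with $r\le r_0$, has \emph{level at least $\nu$} if $\nu(q,1100r)\ge\nu$ for all $q\in B(x,10r)$. We prove by downward induction on $\nu$ that the conclusion holds for all such $(x,r)$, with a constant $E_\nu(n,m)$. For $\nu=\nu_0+1$ there is nothing to prove, and the case $\nu=0$ is the theorem.

Let $(x,r)$ have level at least $\nu$, and put $R=1100r$. Call a pair $(q,s)$ with $s>0$ \emph{admissible} if
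\begin{equation}\label{eq:location}
d(x,q)+10s\le10r,
\end{equation}
and either $\nu(q,s)=\nu$ or $(q,s)=(x,r)$. For every admissible pair,
\begin{equation}\label{eq:compress}
B(x,r)\text{ deforms in }B(x,32r)\text{ into }B(q,2s)\text{ at scale }r.
\end{equation}
This is trivial for $(x,r)$. Otherwise $\nu\le\nu(q,R)\le\nu(q,s)=\nu$, and Lemma \ref{lem:contract} applies, since $B(x,r)\subset B(q,11r)$ and $B(q,22r)\subset B(x,32r)$.

If some admissible pair has $2s\le r_M$, then \eqref{eq:compress} and Lemmas \ref{lem:deform} and \ref{lem:tiny} finish the proof. Otherwise the infimum $s_*$ of the admissible values of $s$ is at least $r_M/2$. Choose an admissible pair $(q,s)$ with $s<2s_*$. Put $\rho=\theta s$, so that $\Lambda\rho\ge1$. By the Bishop--Gromov inequality, $X=\overline B(q,2s)$ is covered by $N\le C$ balls $B(y_l,\rho)$ with $y_l\in X$.

We claim that $(y_l,r')$ has level at least $\nu+1$ whenever $r'\le\Theta\rho$. Let $q'\in B(y_l,10r')$ and $s'=1100r'$. Then $s'\le s/2<s_*$, and
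\[
d(x,q')+10s'\le(10r-10s)+2s+10r'+5s\le10r.
\]
So $(q',s')$ satisfies \eqref{eq:location}. It is not admissible, because $s'<s_*$, and hence $\nu(q',s')\ne\nu$. On the other hand $q'\in B(x,10r)$, which gives $\nu(q',s')\ge\nu(q',R)\ge\nu$. This proves the claim.

By the inductive hypothesis and Proposition \ref{prop:glue}, the pair $(X,B(q,3s))$ is $C(E_{\nu+1})$-efficient at scale $\rho$. Since $B(q,3s)\subset B(x,32r)$, the proof is completed by \eqref{eq:compress} and Lemma \ref{lem:deform}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Put $\rho=r_0/\Theta$. By the Bishop--Gromov inequality, $M$ is covered by at most $C(D)$ balls of radius $\rho$. Theorem \ref{thm:local} and Proposition \ref{prop:glue} show that
\begin{equation}\label{eq:global}
(M,M)\text{ is }C(D)\text{-efficient at scale }1
\end{equation}
for every $\Lambda$ satisfying \eqref{eq:Lambda}. Take $k=m=1$. Then part (a) of Definition \ref{def:efficient}, which concerns all dimensions $j$, is the main assertion of Theorem \ref{thm:A}. For (i) apply it to any cycle in the class. For (ii) apply it to any filling of the given cycle. \qed

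\section{Families of cycles}\label{sec:families}

It remains to pass between discrete and continuous families. We use Almgren's construction \cite{Alm} in the following form. There is $\varepsilon_M>0$ with two properties.

\begin{itemize}
\item[(A1)] A cycle $z$ with $\Fl(z)\le\varepsilon_M$ bounds a chain of mass at most $C_M\Fl(z)$.
\item[(A2)] Let $\Phi:(\mathbb D^m,\partial\mathbb D^m)\to(\Cyc_k(M),0)$ be continuous, and let $\varphi$ be a discrete family over a triangulation of $\mathbb D^m$ that vanishes on the boundary. Suppose that $\Ms(\varphi(\tau))\le\varepsilon_M$ when $\dim\tau\ge1$, and that $\Fl(\Phi(t)+\varphi(v))\le\varepsilon_M$ whenever the point $t$ and the vertex $v$ lie in a common simplex. Then Almgren's isomorphism takes $[\Phi]$ to the class of $\sum_{\dim\tau=m}\varphi(\tau)$.
\end{itemize}

We need an interpolation lemma whose multiplicative constant does not depend on $M$. For a discrete family $\varphi$ and a simplex $\tau$, let $\mu(\tau)$ be the largest mass of $\varphi$ on a vertex of $\tau$. Let $\varepsilon(\tau)$ be its largest mass on a face of positive dimension.

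\begin{lemma}\label{lem:interpolate}
Let $\varphi$ be a discrete family in $M$ over a locally finite complex $T$ of dimension at most $m$. There is a continuous map $\Phi:T\to\Cyc_k(M)$ such that, for every simplex $\tau$, point $t\in\tau$ and vertex $v$ of $\tau$,
\[
\Ms(\Phi(t))\le C\mu(\tau)+C_M\varepsilon(\tau),\qquad
\Fl(\Phi(t)+\varphi(v))\le C_M\varepsilon(\tau).
\]
\end{lemma}

\begin{proof}
Cover $M$ by balls $B(y_l,\rho)$, where $\rho$ is small depending on $M$, and take the lift $\tilde\varphi$ of \eqref{eq:familylift}. For a simplex $\tau$ of dimension $e\ge1$, let $x^\tau$ be the part of $\tilde\varphi(\tau)$ of dimension $k+1$. It has \v Cech degree $e-1$. The equation $\mathsf d\tilde\varphi(\tau)=\tilde\varphi(\partial\tau)$ shows that
\begin{equation}\label{eq:relation}
\delta x^\tau=\sum_{\tau'\text{ a facet of }\tau}x^{\tau'}+\partial(\text{a \v Cech chain})\qquad(e\ge2).
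\end{equation}
For $e=1$ we have $\delta x^\tau=\varphi(\tau)$.

Induction on $e$ in \eqref{eq:lift} gives two estimates. First, all parts of $\tilde\varphi(\tau)$ of dimension greater than $k$ have mass at most $C_M\varepsilon(\tau)$. Second, $\partial x^\tau$ and the $k$-dimensional part of $\tilde\varphi(\tau)$ have mass at most $C\mu(\tau)+C_M\varepsilon(\tau)$. The constant $C$ is independent of the cover, because in these dimensions the factor $2N\rho^{-1}$ multiplies only masses of dimension greater than $k$.

For $\sigma=\{l_1<\dots<l_e\}$ and $t\in\Delta^e$, let $g_{\sigma,t}(p)$ be the Riemannian center of mass \cite{Kar} of the points $p,y_{l_1},\dots,y_{l_e}$ with weights $t_0,\dots,t_e$. For small $\rho$ it is smooth in $(t,p)$ and $2$-Lipschitz in $p$ near $X_\sigma$. Define singular simplices in $\Cyc_k(M)$ by
\[
\psi(v)=\varphi(v),\qquad
\psi(\tau)(t)=\sum_{|\sigma|=e}(g_{\sigma,t})_\#\,\partial x^\tau_\sigma.
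\]
The face $t_0=0$ of $\psi(\tau)$ vanishes, because $g_{\sigma,t}$ is then constant and $k\ge1$. On the face $t_i=0$, for $i\geq 1$, the point $y_{l_i}$ drops out. By \eqref{eq:relation} and $\partial^2=0$, the sum of the faces of $\psi(\tau)$ is $\psi(\partial\tau)$. Thus $\psi$ is a chain map into the unnormalized complex of the simplicial vector space of singular simplices of $\Cyc_k(M)$. For $e\ge1$,
\[
\Ms(\psi(\tau)(t))\le2^k\Ms(\partial x^\tau),\qquad\Fl(\psi(\tau)(t))\le2^{k+1}\Ms(x^\tau).
\]

Normalize $\psi$ and apply (S1). We obtain a continuous map $\Phi$ whose restriction to $\tau$ is a sum of at most $C$ reparametrizations of the $\psi(\tau')$ with $\tau'\subset\tau$. This gives the mass bound. For the flat bound, apply the same description to the chain map obtained by adding $\varphi(v)$ to all vertex values. It corresponds to $\Phi+\varphi(v)$, and all its values on faces of $\tau$ have flat norm at most $C_M\varepsilon(\tau)$.
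\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

After a radial reparametrization we may assume that $\Ms(\Phi(t))\le A$ for $|t|\ge1/2$. Let $E$ be the constant in \eqref{eq:global}, and put $A'=E(A+2)$. This number is independent of $\Lambda$. We fix $\Lambda$ so that \eqref{eq:Lambda} holds and $A'/\Lambda$ is small depending on $M$.

Choose a locally finite triangulation $T$ of the open disc in which $T_0=\{|t|\le3/4\}$ is a subcomplex. We take the simplices so small that the flat oscillation of $\Phi$ on each is much less than $\Lambda^{-m}$ and tends to zero at $\partial\mathbb D^m$. Put $\varphi(v)=\Phi(v)$ on vertices. Using (A1), extend $\varphi$ to a discrete family whose masses on simplices of positive dimension are at most $\Lambda^{-m}$ and tend to zero at $\partial\mathbb D^m$. Its weight on the closure of $T\setminus T_0$ is at most $A+1$.

By \eqref{eq:global}, the map $\varphi:T_0\to G(M)$ is homotopic relative to $\partial T_0$ to a map into $G^{A'}(M)$. Apply (S2) to that map. For some $N$ we obtain a discrete family $\varphi'$ over $\sd^NT_0$ of weight at most $A'$. It agrees with $\varphi\circ\lambda$ on the boundary, and is homotopic to $\varphi\circ\lambda$ relative to the boundary. Since $\pi_m(G(M))=H_{k+m}(M)$,
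\begin{equation}\label{eq:class}
\sum_{\dim\tau=m}(\varphi'+\varphi\circ\lambda)(\tau)\quad\text{is a boundary.}
\end{equation}
Extend $\varphi'$ over $\sd^NT$ by $\varphi\circ\lambda$. Let $\Phi'$ be the map on the open disc given by Lemma \ref{lem:interpolate}. Then
\[
\Ms(\Phi'(t))\le CA'+C_MA'/\Lambda\le CA'+1.
\]
The flat estimate in that lemma shows that $\Fl(\Phi'(t)+\Phi(t))\to0$ as $|t|\to1$. So $\Phi'$ extends continuously to the closed disc, with the same boundary values as $\Phi$.

Finally, consider $\Phi+\Phi'$, which vanishes on $\partial\mathbb D^m$. Extend $\sd^NT_0$ to a finite triangulation of the closed disc, and extend $\varphi'+\varphi\circ\lambda$ over it by zero. Since $A'/\Lambda$ is small, the hypotheses of (A2) hold. By \eqref{eq:class}, the map $\Phi+\Phi'$ is null-homotopic relative to the boundary. Adding $\Phi$ to the null-homotopy gives a homotopy from $\Phi'$ to $\Phi$. \qed

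\subsection{Proof of Corollary \ref{cor:C}}

For (i), apply Theorem \ref{thm:B} with $A=0$ to any map representing $a$. Only $m\le n-k$ occurs, so the constant depends only on $n$ and $\kappa D$. For (ii), homologous cycles lie in the same path component of $\Cyc_k(M)$, and we apply Theorem \ref{thm:B} with $m=1$. \qed

\section{Counterexamples}\label{sec:examples}

Two familiar families show that the form of Theorem \ref{thm:A} is forced. In both we use the Hopf map from the unit sphere $S^3\subset\mathbb C^2$ to $\mathbb{CP}^1$. It is $1$-Lipschitz when $\mathbb{CP}^1$ is the round sphere of area $\pi$.

\begin{proposition}
For every odd $p\geq 3$ there is a closed $3$-manifold of constant curvature $1$ containing a null-homologous mod $2$ cycle of length $2\pi/p$ and filling volume at least $\pi$.
\end{proposition}

\begin{proof}
Let $L$ be the quotient of $S^3$ by the $p$-th roots of unity, and let $f:L\to\mathbb{CP}^1$ be induced by the Hopf map. The image $\gamma$ of the circle $\{z_2=0\}$ has length $2\pi/p$. Let $c_0$ be the pushforward of the hemisphere on which $z_2$ is real and nonnegative. Then $\partial c_0=p\gamma=\gamma$ and $f_\#c_0=[\mathbb{CP}^1]$.

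If $\partial c=\gamma$, then $c+c_0$ is a boundary, because $H_2(L;\Z_2)=0$. Hence $f_\#c=[\mathbb{CP}^1]$, and $\Ms(c)\ge\pi$.
\end{proof}

\begin{proposition}
For every $p\ge1$ there is a closed $5$-manifold $M_p$ with $Sec\ge0$, diameter at most $\sqrt2\,\pi$ and $H_2(M_p;\Z)=\Z$, in which every integral $2$-cycle that does not bound has mass at least $p\pi$.
\end{proposition}

\begin{proof}
Let $M_p$ be the quotient of $S^3\times S^3$ by the free circle action $\zeta\cdot(x,y)=(\zeta^px,\zeta y)$. The curvature bound follows from O'Neill's formula, and passing to the quotient does not increase the diameter. The Hopf map of the second factor makes $M_p$ an $S^3$-bundle over $\mathbb{CP}^1$. Hence $H_2(M_p;\Z)=\Z$ is generated by the section
\[
x=(y_1^p,y_2^p)/|(y_1^p,y_2^p)|.
\]
The Hopf map of the first factor gives a $1$-Lipschitz map $M_p\to\mathbb{CP}^1$, which has degree $p$ on this section. So it has degree at least $p$ in absolute value on every nonzero class.
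\end{proof}

By Theorem \ref{thm:A}, the mod $2$ reduction of the generator of $H_2(M_p;\Z)$ nevertheless has a representative whose area is bounded independently of $p$.

\appendix

\section{Hessian comparison and contraction of balls}\label{sec:comparison}

A locally Lipschitz function $h$ is \emph{$\beta$-concave} if $h(\gamma(t))-\beta t^2/2$ is concave along every unit speed geodesic $\gamma$ in its domain. Such a function has a gradient $\nabla h$ and a unique forward gradient flow \cite[Sections 1--2]{Pet}. A gradient curve has speed $|\nabla h|$, and $h$ increases along it at the rate $|\nabla h|^2$. The time $t$ map of the flow is locally $e^{\beta t}$-Lipschitz. If $z$ and $q$ are joined in the domain by a geodesic of length $d$, then
\begin{equation}\label{eq:support}
h(q)\le h(z)+|\nabla h|(z)\,d+\beta d^2/2.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:contract}]
If $\Sigma(q,R)$ is empty, then so is $\Sigma(q,s)$. In this case $M=B(q,s)$ and there is nothing to prove. Otherwise let $S$ be the sphere of radius $R$ about $q$, and put
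\[
h=d(S,\cdot)-R.
\]
This function is $1$-Lipschitz and vanishes at $q$. By Hessian comparison, the functions $d(w,\cdot)$ with $w\in S$, and therefore also $h$, are $\beta$-concave on $B(q,R/2)$ with $\beta=3/R\ge\coth(R/2)$.

Let $z$ be a point whose distance $d=d(q,z)$ satisfies $s\le d\le33r$. Then $\beta d/2\le0.045$. Choose $\nu(q,R)$ vectors in $\Sigma(q,R)$ with pairwise angles greater than $\pi/4$. Since $\nu(q,s)=\nu(q,R)$, this set cannot be enlarged within $\Sigma(q,s)$. So one of its vectors $v$ makes an angle of at most $\pi/4$ with a minimizing geodesic from $q$ to $z$. For $w=\exp_q(Rv)\in S$, the first variation formula and $\beta$-concavity give
\[
d(w,z)\le R-d\cos(\pi/4)+\beta d^2/2\le R-d/2.
\]
Together with \eqref{eq:support}, this proves that
\begin{equation}\label{eq:annulus}
h(z)\le-d/2\quad\text{and}\quad|\nabla h|(z)\ge1/3\qquad\text{when }s\le d\le33r.
\end{equation}

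Let $z_t$ be a gradient curve starting in $B(q,11r)$. Then $h(z_t)\ge h(z_0)>-11r$, so by \eqref{eq:annulus} the curve stays in $B(q,22r)$. As long as $h(z_t)\le-s$, we have $d(q,z_t)\ge s$, and so $h$ increases at a rate of at least $1/9$. This cannot last until time $99r$. Hence $h(z_{99r})>-s$, and \eqref{eq:annulus} gives $d(q,z_{99r})<2s$.

Up to time $99r$ the flow is locally Lipschitz with constant $e^{99\beta r}=e^{0.27}<2$, and its speed is at most $1$. Rescaling time to $[0,1]$ gives the required deformation.
\end{proof}

\end{document}
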